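\documentclass{amsart}

\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\nabla}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}

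\title[Smoothness of the yield surface]{Smoothness of the yield surface for Bingham and Herschel--Bulkley flows in pipes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the steady flow of a Bingham or Herschel--Bulkley fluid through a straight pipe, and the free boundary between the rigid core and the sheared fluid. For every convex cross-section, we prove that the core is a single convex body with $C^\infty$ boundary of positive curvature, and that a suitable power of the velocity deficit $v$ is smooth up to this boundary. For an arbitrary cross-section, each boundary curve of the core is $C^\infty$ unless it contains a half circle of one critical radius. The smoothness comes from reading $|\D v|^p/v$ as a boundary Harnack quotient, which solves a degenerate equation covered by Schauder theory.
\end{abstract}

\maketitle

\section{Introduction}

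\subsection{Viscoplastic flow in a pipe}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, $1<p<\infty$, and $f>0$ a constant. The steady axial velocity $u$ of a viscoplastic fluid in a pipe with cross-section $\Omega$ is the minimizer in $W_0^{1,p}(\Omega)$ of
\begin{equation}\label{eq:energy}
\int_\Omega\Big(\frac1p|\D u|^p+|\D u|-fu\Big)dx .
\end{equation}
The consistency and the yield stress have been normalized to one, and $f$ is the pressure drop per unit length. The case $p=2$ is the Bingham fluid, and general $p$ gives the Herschel--Bulkley fluid. We assume that the fluid moves, that is, $u\not\equiv0$. The minimizer is nonnegative and continuous in $\overline\Omega$; see \cite{Giu03}. Thus
\[
P:=\{u=\max u\}
\]
is a compact subset of $\Omega$. It moves as a rigid body and is called the \emph{plug}. Its boundary is the cross-section of the \emph{yield surface}. The deficit $v:=\max u-u$ vanishes exactly on $P$, and the Euler--Lagrange equation of \eqref{eq:energy} reads
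\begin{equation}\label{eq:pde}
\div\Big(|\D v|^{p-2}\D v+\frac{\D v}{|\D v|}\Big)=f
\end{equation}
in the following sense.

\begin{definition}
A function $v\in W^{1,p}_{\rm loc}(\cO)$ is a \emph{solution} of \eqref{eq:pde} in an open set $\cO\subset\R^2$ if there is a vector field $Z$, with $|Z|\le1$ and $Z\cdot\D v=|\D v|$ a.e., such that the stress $\sigma:=|\D v|^{p-2}\D v+Z$ satisfies $\div\sigma=f$ in distributions.
\end{definition}

The mathematical study of \eqref{eq:energy} began with Mosolov and Miasnikov \cite{MM65,MM66}, who established the existence of a rigid core and its first qualitative properties. See \cite{DuvLio76,FucSer00} for the variational theory, \cite{SarRoq01} for computed yield surfaces, and \cite{BFO14} for the physical background. With $p=3$, the same operator describes facets of crystals \cite{Spo93}.

For Bingham flow, $H^2$ regularity is due to Brezis \cite{Bre71}. Continuity of the gradient across the plug is recent. It was proved by Giga and Tsubouchi \cite{GigTsu22} for convex solutions and by Tsubouchi \cite{Tsu24} in general. These results do not describe the free boundary. To our knowledge, its smoothness has remained open except where the solution is explicit, as for circular and annular pipes.

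Although $v=|\D v|=0$ on $\partial P$, the theory of the obstacle problem \cite{Caf77} does not apply. The diffusion along the level curves exceeds the diffusion across them by a factor of order $|\D v|^{1-p}$, which is unbounded near $P$. Moreover, the expected growth $v\sim\dist(\cdot,P)^{p/(p-1)}$ does not follow from the equation in the fluid region. Indeed, the radial function with
\begin{equation}\label{eq:example}
|\D v|^{p-1}=\frac{(f|x|-1)^2}{2f|x|}\quad\text{for }|x|>1/f,\qquad v=0\quad\text{for }|x|=1/f,
\end{equation}
solves \eqref{eq:pde} outside the disc of radius $1/f$ and vanishes to a higher order.

\subsection{Boundary Harnack quotients and degenerate equations}

Higher-order boundary Harnack principles, introduced by De Silva and Savin \cite{DeSSav15}, state that the quotient of two solutions vanishing on a boundary is smoother than one would expect. Terracini, Tortone, and Vita \cite{TTV24} derived them from the degenerate equation satisfied by the quotient, using Schauder estimates for the weight $x_n^\alpha$; see also \cite{STV21,DJV24}. Dong and Jeon \cite{DonJeo25} proved such estimates of every order for parabolic systems, and applied them to quotients of solutions of parabolic equations.

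We take this idea from \cite{TTV24,DonJeo25} and apply it to a nonlinear pair. Let $p'=p/(p-1)$, and use the level $t=v$ and a tangential variable $y$ as coordinates near $\partial P$. To leading order, $m=|\D v|^p$ then solves $m_{tt}=p'(m^{-1/p})_{yy}$. The function $t$ solves the same equation, and both vanish on the free boundary. In the variable $s=(p'v)^{1/(2p')}$, their quotient satisfies an equation with the weight $s^{2p'+1}$, to which the estimates of \cite{DonJeo25} apply once the quotient is known to be bounded above and below.

\subsection{Main results}

Throughout the paper we put
\[
w:=(p'v)^{1/p'},\qquad\text{so that}\qquad|\D w|^p=\frac{|\D v|^p}{p'v}.
\]
We denote by $H$ the curvature of a level curve or of $\partial P$, with the sign that makes it nonnegative on the boundary of a convex set. A \emph{critical half circle} of $\partial P$ is a closed half circle of radius $1/f$ which is contained in $\partial P$ and along which the outer normal of $P$ points away from the center.

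Our first theorem is local, and so it covers the plug of any pipe.

\begin{theorem}[Regularity of the yield surface]\label{thm:general}
Let $v\ge0$ be a solution of \eqref{eq:pde} in an open set $\cO\subset\R^2$, and suppose that $P=\{v=0\}$ is nonempty and compact. Then $P$ is the closure of an open set bounded by finitely many disjoint $C^1$ Jordan curves. For each of these curves $\Gamma$, exactly one of the following holds.
\begin{enumerate}[label=\rm(\roman*)]
\item $\Gamma$ contains a critical half circle.
\item $\Gamma$ is of class $C^\infty$, the function $w$ is $C^\infty$ up to $\Gamma$ from outside $P$, and
\[
|\D w|^p=f-H>0\quad\text{on }\Gamma .
\]
\end{enumerate}
\end{theorem}

For convex pipes the first alternative does not occur, and we can describe the plug completely.

\begin{theorem}[Convex pipes]\label{thm:convex}
Let $\Omega\subset\R^2$ be a bounded convex domain, and let the minimizer $u$ of \eqref{eq:energy} be nonzero. Then $P$ is a convex body, and $\Gamma=\partial P$ satisfies {\rm(ii)} of Theorem~\ref{thm:general}. Moreover, $0<H<f$ on $\partial P$.
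\end{theorem}

No smoothness or strict convexity of $\partial\Omega$ is required. For instance, the plug in a long rectangular pipe is smooth and has no flat sides.

\begin{remark}
In case (ii), $v$ is comparable to $\dist(\cdot,P)^{p'}$ near $\Gamma$, and the stress is smooth up to $\Gamma$ from the fluid side. For a Bingham fluid, the velocity is $C^{1,1}$ near $\Gamma$ and piecewise $C^\infty$. It is not $C^2$, since its second normal derivative has a jump of size $f-H$.
\end{remark}

We do not know whether (i) can occur in a nonconvex pipe, and we leave this question open. We also make no claim about rigid zones that stick to the wall.

The main difficulty is the lower bound for $|\D w|$. At a point where $|\D w|$ is nearly minimal and small, the level curve has curvature close to $f$. The sign in the maximum principle is then decided by the Jacobi operator of the circle of radius $1/f$. This operator has a positive strict supersolution precisely on arcs shorter than a half circle. We glue such supersolutions into a weight that depends on both the position and the normal direction. Critical points of $v$, where the maximum principle gives no information, are removed by a continuity method.

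Several ingredients have predecessors. The upper bound for $|\D w|$ is a $P$-function estimate in the spirit of Payne and Philippin \cite{PayPhi79}, which we prove by the two-point method, as in \cite{AndXio19}. Friedman and Phillips \cite{FriPhi84} used bounds of this type to prove convexity of dead cores. The hodograph transform goes back to \cite{KinNir77}. The square-root variable, and the use of maximum principles to keep an interface nondegenerate, appear in the work of Daskalopoulos, Hamilton, and Lee on the Gauss curvature flow with flat sides \cite{DasHam99,DasLee04}.

\subsection{Notation and structure of the paper}

At points where $\D v\ne0$ we write
\begin{gather*}
q=|\D v|,\qquad\frac{\D v}{q}=\nu=(\cos\theta,\sin\theta),\qquad\tau=(-\sin\theta,\cos\theta),\\
\varrho=|\sigma|=1+q^{p-1}.
\end{gather*}
For a function $g$, we let $g_\tau=\D g\cdot\tau$ and $g_{\tau\tau}=D^2g\,\tau\cdot\tau$, and similarly for $\nu$. In particular, $H=\div\nu=\theta_\tau$. The linearization of \eqref{eq:pde} is
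\[
L=\div(a\D\,\cdot\,),\qquad a=\frac{\varrho}{q}\,\tau\otimes\tau+(p-1)q^{p-2}\,\nu\otimes\nu,
\]
and $a(\xi,\xi')$ stands for $a\xi\cdot\xi'$. We put $d=\dist(\cdot,P)$. The symbol $|\cdot|$ denotes the area of a region or the length of a curve. In the $(y,s)$-plane, $D_r=(-r,r)^2$ and $D_r^+=(-r,r)\times(0,r)$. The constants $c,C>0$ may change from line to line and may depend on the solution.

Section~\ref{sec:prelim} collects the quoted results and some identities. Section~\ref{sec:gradient} contains the two-sided bound for $|\D w|$. Theorem~\ref{thm:general} is proved in Section~\ref{sec:higher} and Theorem~\ref{thm:convex} in Section~\ref{sec:convex}. A H\"older estimate for degenerate equations is deferred to the appendix.

\section{Preliminary lemmas}\label{sec:prelim}

We rely on two results from the literature, besides classical elliptic theory.

\begin{theorem}[\cite{Tsu24}]
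Every solution of \eqref{eq:pde} is continuously differentiable.
\end{theorem}

It follows that a solution is classical and $C^\infty$ near each point where $\D v\neq0$. The next statement is the scalar, time-independent case of \cite[Theorem~4.1]{DonJeo25}; see also \cite{DJV24}.

\begin{theorem}\label{thm:schauder}
Let $\alpha>-1$, $k\ge1$, and $0<\ep<1$. Let $\bA,\bg\in C^{k-1,\ep}(\overline{D_r^+})$, where the matrix $\bA$ is uniformly elliptic and need not be symmetric. If $U\in H^1(D_r^+,s^\alpha\,dy\,ds)$ satisfies
\begin{equation}\label{eq:conormal}
\int_{D_r^+}s^\alpha(\bA\D U-\bg)\cdot\D\psi\,dy\,ds=0\quad\text{for all }\psi\in C_c^\infty(D_r),
\end{equation}
then $U\in C^{k,\ep}(\overline{D_{r/2}^+})$.
\end{theorem}

Equation \eqref{eq:pde} has a comparison principle. If $v_1,v_2\in W^{1,p}(D)\cap C(\overline D)$ are solutions in a bounded open set $D$ and $v_1\le v_2$ on $\partial D$, then $v_1\le v_2$ in $D$. To see this, test the difference of the equations with $(v_1-v_2)_+$ and use the strict monotonicity of the stress. The same argument applies to smooth sub- and supersolutions without critical points.

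\begin{lemma}\label{lem:identities}
Let $v$ be a solution. Where $\D v\ne0$, we have $q_\tau=q\theta_\nu$ and
\begin{gather}
(p-1)q^{p-2}q_\nu+\varrho H=f,\qquad Lv=(p-1)(f-H),\label{eq:polar}\\
Lq=q\,a(\D\theta,\D\theta)\ge0,\label{eq:Lq}\\
\varrho\,\theta_{\tau\tau}+(p-1)q^{p-1}\theta_{\nu\nu}+\bb\cdot\D\theta=0,\label{eq:theta}
\end{gather}
where
\begin{equation}\label{eq:b}
\bb=2(p-1)q^{p-1}\theta_\nu\,\tau+\big(p(f-H)-H-2q^{p-1}H\big)\nu .
\end{equation}
Furthermore, for every smooth function $\vp(x,\theta)$,
\begin{equation}\label{eq:Lqphi}
\begin{split}
L\big(q\,\vp(x,\theta(x))\big)={}&\varrho\big[(\vp+\vp_{\theta\theta})H^2+2\vp_{\theta\tau}H+\vp_{\tau\tau}\big]+\bb\cdot\D_x\vp\\
&+(p-1)q^{p-1}\big[(\vp+\vp_{\theta\theta})\theta_\nu^2+2\vp_{\theta\nu}\theta_\nu+\vp_{\nu\nu}\big].
\end{split}
\end{equation}
Here the subscripts $\tau,\nu$ on $\vp$ refer to derivatives in $x$ with $\theta$ held fixed.
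\end{lemma}

\begin{proof}
The symmetry of $D^2v$ gives $q_\tau=q\theta_\nu$. The identities \eqref{eq:polar} follow from $\sigma=\varrho\nu$ and $a\D v=(p-1)q^{p-1}\nu$. Differentiating the equation, we find $L(qe^{i\theta})=0$. After division by $e^{i\theta}$, the real part is \eqref{eq:Lq} and the imaginary part is $\div(q^2a\D\theta)=0$.

Next, $\div(\nu\otimes\nu)=H\nu+\theta_\nu\tau=-\div(\tau\otimes\tau)$ and
\[
q^2a=(q+q^p)\,\tau\otimes\tau+(p-1)q^p\,\nu\otimes\nu .
\]
Together with $q_\tau=q\theta_\nu$ and \eqref{eq:polar}, this gives $\div(q^2a)=q\bb$, and hence \eqref{eq:theta}. Finally, apply $L(q\Phi)=\Phi Lq+q^{-1}\div(q^2a\D\Phi)$ to $\Phi=\vp(x,\theta(x))$. The chain rule and $\div(q^2a\D\theta)=0$ yield \eqref{eq:Lqphi}.
\end{proof}

Since $q^{p-1}=w|\D w|^{p-1}$, the first equation in \eqref{eq:polar} is equivalent to
\begin{equation}\label{eq:w}
(p-1)w|\D w|^{p-2}w_{\nu\nu}+|\D w|^p+\big(1+w|\D w|^{p-1}\big)H=f .
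\end{equation}

\section{Gradient estimates near the plug}\label{sec:gradient}

Let $v$ and $P$ be as in Theorem~\ref{thm:general}. We replace $\cO$ by the part of a small sublevel set that lies near $P$. We may thus assume that $\cO$ is bounded, that $v$ is Lipschitz on $\overline\cO$, and that for some $t_*\le1$ we have $v<t_*$ in $\cO$ and $v=t_*$ on $\partial\cO$.

\subsection{The upper bound}

\begin{lemma}\label{lem:upper}
There is $\la>0$ such that $|w(x)-w(y)|\le\la|x-y|$ on $\overline\cO$. In the setting of Theorem~\ref{thm:convex}, this holds on $\overline\Omega$ with $\la=f^{1/p}$.
\end{lemma}

\begin{proof}
For $0<\ep<1$, the function $W=(p'(v+\ep))^{1/p'}$ is of class $C^1$ and satisfies \eqref{eq:w} where $\D W\ne0$. We first look for $\la>f^{1/p}$, independent of $\ep$, such that
\begin{equation}\label{eq:bdry-lip}
W(x)-W(y)\le\la|x-y|\quad\text{whenever $x$ is a boundary point.}
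\end{equation}
In $\cO$ any large $\la$ will do, since $W(x)-W(y)\le Ct_*^{-1/p}(v(x)-v(y))$.

In a convex $\Omega$, every $\la>f^{1/p}$ will do. Let $\ell$ be the distance to a supporting line at $x$. If $W+\la\ell$ had an interior minimum, then $|\D W|=\la$ and $D^2W\ge0$ there, so that \eqref{eq:w} would give $\la^p\le f$. Hence the minimum is attained on $\partial\Omega$ and equals $W(x)$, which implies \eqref{eq:bdry-lip}.

Now suppose that $W(x)-W(y)-\la|x-y|$ has a positive maximum at $(x,y)$. Both points are interior, by \eqref{eq:bdry-lip} and because $W$ is maximal on the boundary. We have $\D W(x)=\D W(y)=\la\nu$ with $\nu=(x-y)/|x-y|$. Moving each point along $\nu$, and both points together along $\tau$, we get
\[
W_{\nu\nu}(x)\le0\le W_{\nu\nu}(y),\qquad H(x)\le H(y).
\]
By \eqref{eq:w},
\[
\big(1+\la^{p-1}W(y)\big)H(y)\le f-\la^p\le\big(1+\la^{p-1}W(x)\big)H(x).
\]
This is impossible, since $H(x)\le H(y)<0$ and $W(x)>W(y)$. We let $\ep\to0$, and in the convex case also $\la\downarrow f^{1/p}$.
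\end{proof}

The lemma gives $q^p\le Cv$ and $|\sigma|\le1+\la^pd$. Applying the divergence theorem to mollifications of $\sigma$, we obtain
\begin{equation}\label{eq:flux}
f|F|\le|\partial F|+\la^p\int_{\partial F}d\;d\cH^1
\end{equation}
for every open set $F\Subset\cO$ with piecewise $C^1$ boundary. In a convex pipe, \eqref{eq:flux} holds for $F\Subset\Omega$ with $\la^p=f$.

\subsection{The \texorpdfstring{$C^1$}{C1} regularity of the free boundary}

Since $v$ is only known to be $C^1$, Sard's theorem is not available. The following lemma replaces it.

\begin{lemma}\label{lem:levels}
There are levels $t_j\downarrow0$ such that $\Sigma_j:=\{v=t_j,\ \D v\neq0\}$ is a finite union of disjoint smooth Jordan curves, each of length at least $c$, and
\begin{equation}\label{eq:W22}
\int_{\Sigma_j}(1+H^2)\,d\cH^1\le C .
\end{equation}
Moreover, $\Sigma_j=\partial E_j$ for an open set $E_j$ with $\{v<t_j\}\subset E_j\subset\{v\le t_j\}$, and every component $E$ of $E_j$ satisfies $|\partial E|\le f|E|$.
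\end{lemma}

\begin{proof}
Let $R=\{q>0\}$ and $0<T<t_*/4$. Testing the equation with $(2T-v)_+$, we get
\begin{equation}\label{eq:length}
\int_{\{v<2T\}}q\,dx\le\int_{\{v<2T\}}\sigma\cdot\D v\,dx=f\int_\cO(2T-v)_+\,dx\le CT .
\end{equation}
Let $\eta=\eta(v)$ equal $1$ for $v\le T$ and $0$ for $v\ge2T$, with $|\eta'|\le C/T$. For $k\geq1$, we test \eqref{eq:Lq} with $(q^k-\ep)_+\eta^2$, which has compact support in $R$. By the Cauchy--Schwarz inequality and the limit $\ep\to0$,
\[
\int_{R\cap\{v<T\}}q^{k-1}\big(q^{-1}q_\tau^2+(p-1)q^{p-2}q_\nu^2\big)dx\le\frac{C}{T^2}\int_{\{v<2T\}}q^{k+p+1}dx .
\]
The choice $k=1$ shows that $q_\tau$ is integrable on $R\cap\{v<T\}$. For $k=p$, we use $q^p\le Cv$, \eqref{eq:polar}, and \eqref{eq:length} to obtain
\[
\int_{R\cap\{v<T\}}q\,(1+H^2)\,dx\le CT .
\]
By the coarea formula, there is $t\in(0,T)$ such that $\Sigma=R\cap\{v=t\}$ satisfies \eqref{eq:W22}, the integral $\int_\Sigma|q_\tau|/q\,d\cH^1$ is finite, and $\cH^1(\{v=t\}\setminus R)=0$.

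On each component $\gamma$ of the one-dimensional manifold $\Sigma$, the function $\log q$ has finite variation. So $q$ is bounded below on $\gamma$, and $\gamma$ is compact. Thus $\gamma$ is a Jordan curve. If it is shorter than $\dist(\{v\le t_*/4\},\partial\cO)$, then it bounds a domain $D\Subset\cO$, and
\[
|\gamma|\le\int_\gamma\varrho\,d\cH^1=f|D|\le\frac{f}{4\pi}|\gamma|^2 .
\]
Hence $|\gamma|\ge c$ in all cases, and there are finitely many components.

A relatively closed $\cH^1$-null set cannot disconnect a planar domain. Therefore, on each component of $\cO\setminus\Sigma$ we have either $v\le t$ or $v\ge t$. The union of the components of the first kind has boundary $\Sigma$ and outer normal $\nu$. For each such component $E$, the divergence theorem gives $f|E|=\int_{\partial E}\varrho\,d\cH^1\ge|\partial E|$. It remains to let $T\to0$.
\end{proof}

\begin{lemma}\label{lem:C1}
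The set $P$ is the closure of an open set bounded by finitely many disjoint $C^1$ Jordan curves. Along a subsequence, each of them is the $C^1$ limit of exactly one component of $\Sigma_j$. Every component $P_0$ of $P$ satisfies $|\partial P_0|\le f|P_0|$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:levels}, we may assume that the number of components of $\Sigma_j$ is constant and that their constant speed parametrizations converge in $C^1$ to closed immersed curves. Since $E_j$ decreases to $P$, the union of the limit curves is $\partial P$. All the assertions follow if no point is covered twice.

Suppose that $x_0$ is covered $N\ge2$ times. Limits of disjoint arcs cannot cross transversally, so the $N$ branches have a common tangent, which we take to be horizontal. Fix a small $r>0$. For large $j$, the part of $\Sigma_j$ in the square of side $2r$ centered at $x_0$ consists of $N$ disjoint graphs, all within distance $r/2$ of the tangent line. The region between the two lowest graphs lies either in $E_j$ or in its complement. Let $F_j$ be obtained from $E_j$ by removing or adding this region. Then
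\[
|\partial F_j|\le|\partial E_j|-2r,\qquad|F_j|\ge|E_j|-4r^2,\qquad\int_{\partial F_j}d\;d\cH^1\le Cr^2+o(1)
\]
as $j\to\infty$. From $|\partial E_j|\le f|E_j|$ and \eqref{eq:flux} for $F_j$, we deduce $2r\le Cr^2$. This is false for small $r$.
\end{proof}

\subsection{The lower bound}

We fix a component $\Gamma$ of $\partial P$ with outer normal $\nu_\Gamma$. Let $\Gamma_j$ be the component of $\Sigma_j$ that converges to $\Gamma$, and let $A_j$ be the open collar between $\Gamma$ and $\Gamma_j$. For large $j$ we have $v>0$ in $A_j$. The goal of this subsection is the following nondegeneracy result.

\begin{proposition}\label{prop:lower}
Suppose that $\Gamma$ contains no critical half circle. Then, for some $j$, we have $c\le|\D w|\le C$ in $A_j$. Moreover, at each point of $A_j$ the angle between $\D w$ and the normal at a nearest point of $\Gamma$ is at most $1/3$.
\end{proposition}

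For a function $\vp(x,\theta)$, we write $\nu=(\cos\theta,\sin\theta)$ and $\tau=(-\sin\theta,\cos\theta)$, and define
\[
\cM\vp:=f^2(\vp+\vp_{\theta\theta})+2f\vp_{\theta\tau}+\vp_{\tau\tau}-f\vp_\nu .
\]
This is the value of \eqref{eq:Lqphi} at $q=0$ and $H=f$. The hypothesis on $\Gamma$ is used only in the next lemma.

\begin{lemma}\label{lem:weight}
There is a smooth positive function $\vp$ on $\R^2\times(\R/2\pi\mathbb Z)$ such that $\cM\vp(x,\theta)\le-2$ whenever $x\in\Gamma$ and $\nu=\nu_\Gamma(x)$.
\end{lemma}

\begin{proof}
Let $b=x-\nu/f$. In the variables $(b,\theta)$ we have $\cM=f^2(\partial_\theta^2+1)$. For $b\in\R^2$, consider the compact set
\[
K_b=\{\theta:\ b+\nu/f\in\Gamma\ \text{ and }\ \nu_\Gamma(b+\nu/f)=\nu\}.
\]
By hypothesis, it contains no interval of length $\pi$. It is therefore covered by the interiors of finitely many disjoint closed intervals of length less than $\pi$. On such an interval, with midpoint $\theta_*$, we put $\vp^b(\theta)=\cos k(\theta-\theta_*)$, where $k>1$ is so close to $1$ that this function is positive. We extend $\vp^b$ to a smooth positive function on the circle.

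Then $(\partial_\theta^2+1)\vp^b<0$ on a neighborhood of $K_b$. By compactness, this neighborhood contains $K_{b'}$ for all $b'$ near $b$. We glue the functions $\vp^b$ by a partition of unity in $b$, which commutes with $\partial_\theta$, and multiply the result by a large constant.
\end{proof}

By continuity, we can choose $\delta\in(0,1/4)$ and a smooth unit vector field $\nu_0$ on a neighborhood of $\Gamma$ with two properties. The angle between $\nu_0$ and $\nu_\Gamma$ is less than $\delta/8$ on $\Gamma$, and
\begin{equation}\label{eq:M}
\cM\vp(x,\theta)\le-1\quad\text{if the angle between $\nu$ and $\nu_0(x)$ is at most }\delta .
\end{equation}
Let $\zeta_j$ be the mollification, at the scale $\sup_{A_j}d$, of the signed distance to $\Gamma$. Since $\nu_\Gamma$ is uniformly continuous, we have on $A_j$, as $j\to\infty$,
\begin{equation}\label{eq:zeta}
\zeta_j\to0,\qquad\zeta_jD^2\zeta_j\to0,\qquad|\D\zeta_j-\nu_\Gamma(\text{nearest point})|\to0
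\end{equation}
uniformly.

In the next lemma, $V$ is an arbitrary solution without critical points, and $q,\theta,H,L$ refer to $V$. We denote by $\vartheta\in(-\pi,\pi]$ the angle from $\nu_0$ to $\D V$.

\begin{lemma}\label{lem:max}
There are $K,c_0>0$ such that the following holds for all large $j$. Let $V$ be a solution without critical points in an open set $A\subset A_j$, and suppose that
\begin{equation}\label{eq:angle}
|\vartheta|+K\zeta_j^2\le\delta\quad\text{in }A.
\end{equation}
\begin{enumerate}[label=\rm(\alph*)]
\item The inequality \eqref{eq:angle} is strict at every point of $A$.
\item Let $0<c\le c_0$. Let either $G\equiv c$, or $G(t)=ct^{1/p}$ and $0<V\le1$. Then $\Psi=q\,\vp(x,\theta)-G(V)$ has no negative local minimum in $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Locally $\theta=\theta_0+\vartheta$, where $\theta_0$ is the argument of $\nu_0$. Let $C_0$ bound $\D\theta_0$ and $D^2\theta_0$. By \eqref{eq:theta} and \eqref{eq:b},
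\begin{equation}\label{eq:theta-bound}
|\theta_{\tau\tau}+\omega\theta_{\nu\nu}|\le C_1(1+|\D\theta|^2),\qquad\omega=\frac{(p-1)q^{p-1}}{\varrho}\in(0,p-1),
\end{equation}
with $C_1$ depending only on $p$ and $f$. We choose $K$ so that
\[
K\delta^2/32>p(C_0+2)+C_1\big(1+(C_0+2)^2\big).
\]
By \eqref{eq:zeta}, for large $j$ the function $\zeta=\zeta_j$ satisfies on $A_j$
\[
K\zeta^2\le\delta/4,\qquad K|\zeta|\big(|\D\zeta|+|D^2\zeta|\big)\le1,\qquad|\D\zeta|\ge1/2,
\]
and the angle between $\D\zeta$ and $\nu_0$ is at most $\delta/4$.

Suppose that equality holds in \eqref{eq:angle} at some point, say with $\vartheta>0$; the other sign is treated in the same way. There the angle between $\nu$ and $\D\zeta$ lies in $[\delta/2,5\delta/4]$, so $|\zeta_\tau|\ge\delta/8$. Since $\theta-\theta_0+K\zeta^2$ has a maximum at that point,
\[
|\D\theta|\le C_0+2,\qquad D^2\theta\le(C_0+2)I-2K\,\D\zeta\otimes\D\zeta .
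\]
Hence $\theta_{\tau\tau}+\omega\theta_{\nu\nu}\le p(C_0+2)-K\delta^2/32$, contrary to \eqref{eq:theta-bound}.

(b) We compute at a negative local minimum. The symbols $O(\cdot)$ and $o(1)$ involve only $\vp$, $p$, and $f$, and $o(1)\to0$ as $c\to0$. Since $q\vp<G$, we have $q=o(1)$ and
\[
G'q^{p-1}\le CG'G^{p-1}=o(1).
\]
The condition $\D\Psi=0$ and the identity $q_\tau=q\theta_\nu$ give
\[
\vp\theta_\nu+\vp_\tau+\vp_\theta H=0,\qquad\vp\,\frac{q_\nu}{q}+\vp_\nu+\vp_\theta\theta_\nu=G' .
\]
Thus $\theta_\nu=O(1+|H|)$ and $q_\nu/q=G'/\vp+O(1+|H|)$. Inserting this in \eqref{eq:polar}, we find
\begin{equation}\label{eq:f-H}
f-H=e+O\big(q^{p-1}(1+|H|)\big),\qquad e:=\frac{(p-1)G'q^{p-1}}{\vp}=o(1).
\end{equation}
Therefore $H=f+o(1)$, $\theta_\nu=O(1)$, and $\bb=-f\nu+o(1)$. By \eqref{eq:Lqphi} and \eqref{eq:M},
\[
L(q\vp)=\cM\vp+o(1)\le-1+o(1).
\]

Both choices of $G$ satisfy $G''=-(p-1)(G')^2/G$. Together with $q\vp<G$, this gives $G''q^p\ge-G'e$. Hence, by \eqref{eq:polar} and \eqref{eq:f-H},
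\[
L\big(G(V)\big)=(p-1)\big(G'(f-H)+G''q^p\big)\ge-CG'q^{p-1}=o(1).
\]
We conclude that $L\Psi<0$ if $c$ is small. But $L\Psi=\operatorname{tr}(aD^2\Psi)\ge0$ at a local minimum, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We use smooth coordinates $(y,r)$ near $\Gamma$, with $y$ periodic, in which $\nu_0=\partial_r$. Then $\Gamma$ and $\Gamma_j$ are graphs $r=h_\Gamma(y)$ and $r=h_j(y)$, and $h_j\to h_\Gamma$ in $C^1$. We fix $j$ so large that Lemma~\ref{lem:max} applies and $K\zeta_j^2\le\delta/4$ on $\overline{A_j}$. We also require that every graph within $C^1$ distance $2\sup_{i\ge j}\|h_i-h_\Gamma\|_{C^1}$ of $h_\Gamma$ has its normal within an angle $\delta/2$ of $\nu_0$.

Let $i>j$ be so large that $\Gamma_i\subset A_j$. In Steps 1--3 we show that, between $\Gamma_i$ and $\Gamma_j$, the function $v$ has no critical points and satisfies \eqref{eq:angle}. The constants in these steps may depend on $i$.

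\step{1} We set up a path of Dirichlet problems. Recall that $\D v\ne0$ on $\Gamma_j$. Hence, for $t'<t_j$ close to $t_j$, the set $\{v=t'\}$ contains a graph $r=h^0(y)$ which is $C^1$ close to $\Gamma_j$. Between the two curves, $v$ has no critical points and \eqref{eq:angle} holds strictly. For $0\le\mu\le1$, let
\[
h^\mu=(1-\mu)h^0+\mu h_i,\qquad A^\mu=\{h^\mu<r<h_j\},\qquad\chi=\frac{r-h^\mu}{h_j-h^\mu}.
\]
The function $\chi$ has no critical points in $\overline{A^\mu}$. For $k$ large, the $p$-Laplacians of $e^{k\chi}$ and $-e^{-k\chi}$ are respectively positive and negative, uniformly in $\mu$. The term $\div(\D V/|\D V|)$ is unchanged when $V$ is composed with an increasing function. So for a large $\ell_*\ge1$,
\[
\underline V=\ell_*\frac{e^{k\chi}-1}{e^k-1}\qquad\text{and}\qquad\overline V=\ell_*\frac{1-e^{-k\chi}}{1-e^{-k}}
\]
are a subsolution and a supersolution of \eqref{eq:pde} in $A^\mu$, for every $\mu$.

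Let $\Pi$ be the polygonal path in the $(\mu,\ell)$-plane with consecutive vertices
\[
(0,t_j-t'),\qquad(0,\ell_*),\qquad(1,\ell_*),\qquad(1,t_j-t_i).
\]
We call $(\mu,\ell)\in\Pi$ \emph{good} if there is a solution $V\in C^{2,1/2}(\overline{A^\mu})$, equal to $0$ on $\{r=h^\mu\}$ and to $\ell$ on $\Gamma_j$, which has no critical points in $\overline{A^\mu}$ and satisfies \eqref{eq:angle}. The first vertex is good, with $V=v-t'$.

\step{2} We prove uniform bounds at good points. By comparison,
\[
\underline V-(\ell_*-\ell)\le V\le\overline V,
\]
which bounds $|\D V|$ from above on both boundary curves. On the middle segment of $\Pi$, the same inequalities give $\partial_rV\ge c$ on both curves. On the last segment we use instead
\[
v-t_i\le V\le v-t_j+\ell .
\]
The first inequality is an equality on $\Gamma_i$, and the second on $\Gamma_j$. Thus $\partial_rV\ge\partial_rv\ge c$ on both curves. The first segment is handled in the same way, with $t'$ in place of $t_i$.

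In particular, $|\vartheta|\le\delta/2$ on $\partial A^\mu$. By Lemma~\ref{lem:max}(a), the inequality \eqref{eq:angle} is strict on $\overline{A^\mu}$. Next, \eqref{eq:Lq} and the maximum principle give $q\le C$, and Lemma~\ref{lem:max}(b) with a small constant $G$ gives $q\ge c$. On this range of gradients the equation is smooth and uniformly elliptic. The global H\"older estimate for the gradient \cite[Theorem~13.2]{GilTru01} and Schauder's estimates now bound $V$ uniformly in $C^3(\overline{A^\mu})$.

\step{3} By Step 2, the set of good points is closed in $\Pi$. It is also open, by the implicit function theorem. Indeed, $L$ is invertible with Dirichlet conditions, and the conditions $\D V\ne0$ and \eqref{eq:angle}, being strict, survive a small perturbation. So the last vertex is good. By the comparison principle, the corresponding solution is $v-t_i$.

\step{4} Letting $i\to\infty$, we see that $v$ has no critical points in $A_j$ and satisfies \eqref{eq:angle} there. This gives the bound on the angle. The function $\Psi=q\vp-cv^{1/p}$ extends continuously by zero to $\Gamma$, and it is positive on $\Gamma_j$ if $c$ is small. By Lemma~\ref{lem:max}(b), $\Psi\ge0$ in $A_j$. This is the lower bound for $|\D w|$, and the upper bound is Lemma~\ref{lem:upper}.
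\end{proof}

\section{Higher order regularity}\label{sec:higher}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The first assertion is Lemma~\ref{lem:C1}. Since (ii) implies $H<f$, the two alternatives exclude each other. We assume that (i) fails and prove (ii) near a point $x_0\in\Gamma$. We may take $x_0=0$ and $\nu_\Gamma(0)=e_2$.

\step{1} We perform a hodograph transform. By Proposition~\ref{prop:lower}, near $0$ and outside $P$ we have
\[
\nu=(-\sin\phi,\cos\phi),\qquad|\phi|\le1/2,\qquad c\le Q:=|\D w|^p\le C .
\]
We may therefore use $(y,z)=(x_1,w)$ as coordinates. The inverse map is $x_2=h(y,z)$, where $h$ is smooth for $z>0$, is Lipschitz up to $z=0$, and satisfies
\begin{equation}\label{eq:h}
h_y=\tan\phi,\qquad h_z=\frac{Q^{-1/p}}{\cos\phi}.
\end{equation}
In these coordinates $H=-(\sin\phi)_y$, $\varrho=1+zQ^{1/p'}$, and $\partial_\nu=-\sin\phi\,\partial_y+Q^{1/p}\partial_z$. With $S:=\varrho\sin\phi$, equation \eqref{eq:w} and the identity $h_{yz}=h_{zy}$ become
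\begin{align}
S_y&=Q+\frac{z}{p'}Q_z-f,\label{eq:E1}\\
\phi_z&=\cos\phi\,(Q^{-1/p})_y+Q^{-1/p}\sin\phi\;\phi_y .\label{eq:E2}
\end{align}

\step{2} We derive degenerate equations for $\phi$ and for the quotient $Q$. Put $z=s^2$. Differentiating \eqref{eq:E1} in $y$ gives
\[
\big(s^{2p'-1}S_y\big)_y-\frac1{2p'}\big(s^{2p'-1}\,sQ_y\big)_s=0 .
\]
By \eqref{eq:E2} and the definition of $S$,
\begin{gather*}
sQ_y=\frac{p}{\cos\phi}\Big(sQ\sin\phi\;\phi_y-\frac12Q^{1+1/p}\phi_s\Big),\\
S_y=\varrho\cos\phi\;\phi_y+\frac{s}{p'}Q^{-1/p}\sin\phi\;(sQ_y).
\end{gather*}
Hence, with derivatives taken in $(y,s)$,
\begin{equation}\label{eq:phi}
\div\big(s^{2p'-1}\bA_1\D\phi\big)=0,\qquad\bA_1=\diag\Big(\cos\phi,\ \frac{(p-1)Q^{1+1/p}}{4\cos\phi}\Big)+O(s).
\end{equation}

To compute $S_z$, we replace $\phi_z$ by means of \eqref{eq:E2}, and then $\phi_y$ by means of \eqref{eq:E1}, that is,
\begin{equation}\label{eq:phi-y}
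\varrho\cos\phi\;\phi_y=Q-f+\frac z{p'}\big(Q_z-Q^{-1/p}\sin\phi\;Q_y\big).
\end{equation}
The result is $S_z=-\Lambda Q_y+BsQ_s+g$, where
\begin{gather*}
\Lambda=\frac1p\,\varrho\,Q^{-1-1/p}\cos^2\phi+\frac{s^2}{p'}Q^{-2/p}\sin^2\phi,\\
B=\frac1{p'}Q^{-1/p}\sin\phi,\qquad g=Q^{-1/p}(2Q-f)\sin\phi .
\end{gather*}
On the other hand, the $z$-derivative of the right-hand side of \eqref{eq:E1} equals $\frac1{4p'}s^{-2p'-1}(s^{2p'+1}Q_s)_s$. Thus $S_{yz}=S_{zy}$ reads
\begin{equation}\label{eq:Q}
\div\big(s^{2p'+1}\bA_2\D Q\big)=\big(s^{2p'+1}g\big)_y,\qquad\bA_2=\begin{pmatrix}\Lambda&-Bs\\0&1/(4p')\end{pmatrix}.
\end{equation}
The entries of $\bA_1$ and $\bA_2$, as well as $g$, are smooth functions of $(s,\phi,Q)$. By the bounds in Step 1, both matrices are bounded and uniformly elliptic in a small square $D_r^+$.

\step{3} We now bootstrap. The exponents $2p'\pm1$ are larger than $1$, and $\phi,Q$ are bounded. By Lemma~\ref{lem:holder}, in a smaller square $\phi$ and $Q$ have finite weighted energy, satisfy \eqref{eq:phi} and \eqref{eq:Q} in the sense of \eqref{eq:conormal}, and are of class $C^\ep$ up to $s=0$. If $\phi,Q\in C^{k-1,\ep}$, then so are $\bA_1$, $\bA_2$, and $g$, and Theorem~\ref{thm:schauder} gives $\phi,Q\in C^{k,\ep}$. This can be done near every point of the segment $\{s=0\}$. By induction, $\phi$ and $Q$ are $C^\infty$ functions of $(y,s)$ up to $s=0$.

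\step{4} We return to the variable $z$. Let $\phi_k(y)$ and $Q_k(y)$ be the Taylor coefficients in $s$ at $s=0$. Let $k$ be odd, and assume that all odd coefficients of lower order vanish identically. By \eqref{eq:E2}, $\phi_s$ is $2s$ times a function whose coefficient of order $k-2$ is zero. Hence $\phi_k=0$. Since $S=(1+s^2Q^{1/p'})\sin\phi$, the coefficient of order $k$ of $S$ then vanishes, and \eqref{eq:E1} gives $(1+\frac k{2p'})Q_k=0$.

Thus $\phi$ and $Q$ extend to smooth even functions of $s$. By Whitney's theorem \cite{Whi43}, they are smooth functions of $(y,z)$ up to $z=0$. By \eqref{eq:h} the same is true of $h$, and $h_z>0$. Therefore $\Gamma=\{x_2=h(x_1,0)\}$ is smooth, and $w$ is smooth up to $\Gamma$. Setting $z=0$ in \eqref{eq:E1}, we obtain $f-H=Q>0$ on $\Gamma$.
\end{proof}

\section{Convex pipes}\label{sec:convex}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Lemma~\ref{lem:C1} applies to $v=\max u-u$. We divide the proof into four steps.

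\step{1} We show that each component $P_0$ of $P$ is convex. It has no holes. Indeed, a hole would be contained in $\Omega$, and testing the equation with $v$ in it would give $v=0$ there. So $P_0$ is a closed Jordan domain.

If $P_0$ is not convex, then the boundary of its convex hull contains a segment $I$ which meets $P_0$ only at its endpoints. Together with an arc $\gamma\subset\partial P_0$, this segment bounds a region $R$ outside $P_0$. From each point of $I$, the inward perpendicular stays in $R$ until it reaches $\gamma$. Hence $\int_Id\;d\cH^1\le|R|$. We apply \eqref{eq:flux}, with $\la^p=f$, to the interior of $P_0\cup\overline R$:
\[
f|P_0|+f|R|\le|\partial P_0|-|\gamma|+|I|+f|R| .
\]
Since $|\partial P_0|\le f|P_0|$, we get $|\gamma|\le|I|$, which is absurd.

\step{2} We exclude critical half circles. Let $r_0$ be the inradius of $P_0$. The inner parallel sets of $P_0$ are convex and have smaller perimeter, so
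\[
|P_0|<r_0|\partial P_0|\le r_0f|P_0| .
\]
Thus $r_0>1/f$. A convex set whose boundary contains a critical half circle lies in a strip of width $2/f$. Hence $\partial P_0$ contains none, and Theorem~\ref{thm:general}(ii) holds on $\partial P_0$.

\step{3} We prove that $P$ is connected. Let $b_0=(0,0)$ and $b_1=(l,0)$, with $l>0$, be the centers of discs of radius $1/f$ contained in two components. Let $w_*$ be the value of $w$ on $\partial\Omega$, and put $\rho=1/f+w_*f^{-1/p}$. By Lemma~\ref{lem:upper}, the open discs of radius $\rho$ centered at $b_0$ and $b_1$ lie in $\Omega$. By convexity, so does the rectangle $(0,l)\times(-\rho,\rho)$. The function
\[
V_0=\frac1{p'}\Big(f^{1/p}\big(|x_2|-1/f\big)_+\Big)^{p'}
\]
is a solution of \eqref{eq:pde}, with stress $fx_2e_2$. On the vertical sides of the rectangle, $v\le V_0$ by Lemma~\ref{lem:upper}. On the horizontal sides, $V_0=\max v$. By comparison, $v\le V_0$ in the rectangle. So the segment from $b_0$ to $b_1$ lies in $P$, and the two components coincide.

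\step{4} It remains to show that $H>0$ on $\partial P$. The set $\{H>0\}$ is open and nonempty. If it is not all of $\partial P$, we take $x_0$ to be an endpoint of one of its arcs and use the coordinates $(y,s)$ of Section~\ref{sec:higher}. The function $U=f-Q$ is smooth and even in $s$, is nonnegative by Lemma~\ref{lem:upper}, and equals $H$ on $s=0$. After a reflection, $U(0,0)=0$ and $U(y,0)>0$ for small $y>0$.

We expand $g_y=g_QQ_y+g_\phi\phi_y$ in \eqref{eq:Q} and use \eqref{eq:phi-y}. This gives
\[
\Lambda U_{yy}-BsU_{ys}+\frac1{4p'}\Big(U_{ss}+\frac{2p'+1}{s}U_s\Big)+\beta_1U_y+\beta_2sU_s+\beta_0U=0
\]
with bounded coefficients. By the strong maximum principle, $U>0$ for $s\ne0$. Hence $U>0$ in a small open disc which is centered on the axis $\{s=0\}$ and has the origin on its boundary.

The usual proof of Hopf's lemma \cite[Lemma~3.4]{GilTru01} works in this disc, for two reasons. First, for the radial barrier $\psi=e^{-k|X-X_0|^2}-e^{-k|X_0|^2}$, where $X=(y,s)$ and $X_0$ is the center, the singular term $\psi_s/s=-2ke^{-k|X-X_0|^2}$ is only linear in $k$. Second, at a minimum of a smooth even function on the axis, $s^{-1}\partial_s$ acts as $\partial_s^2$ and has the right sign. We obtain $U_y(0,0)>0$, which contradicts $U\ge0$.
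\end{proof}

\appendix
\section{A H\"older estimate for degenerate equations}

The following lemma is a version of the De Giorgi--Nash--Moser theorem. We include the proof because our weights are not in the class $A_2$ and our matrices are not symmetric.

\begin{lemma}\label{lem:holder}
Let $\alpha>1$, let $\bA$ be bounded, measurable, and uniformly elliptic in $D_r^+$, and let $\bg$ be bounded. Suppose that $U\in H^1_{\rm loc}(D_r^+)\cap L^\infty(D_r^+)$ solves $\div(s^\alpha\bA\D U)=\div(s^\alpha\bg)$ in the open set $D_r^+$. Then, for every $r'<r$, the function $U$ belongs to $H^1(D_{r'}^+,s^\alpha\,dy\,ds)$, satisfies \eqref{eq:conormal} in $D_{r'}^+$, and is H\"older continuous in $\overline{D_{r'}^+}$.
\end{lemma}

\begin{proof}
Let $\chi_\ep(s)$ vanish for $s\le\ep$ and equal $1$ for $s\ge2\ep$, with $|\chi_\ep'|\le C/\ep$. Then
\[
\int_{D_r^+}s^\alpha|\D\chi_\ep|^2\le C\ep^{\alpha-1}\to0 .
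\]
Testing with $U\psi^2\chi_\ep^2$, where $\psi\in C_c^\infty(D_r)$, we get the energy bound. Testing with $\psi\chi_\ep$, we get \eqref{eq:conormal}, also for bounded $\psi$ of finite weighted energy with compact support in $D_r$.

The Sobolev inequality with the weight $s^\alpha$ holds on the half-plane, with effective dimension $2+\alpha$, for functions that need not vanish on $\{s=0\}$; see \cite[Theorem~1.3]{CabRos13}. De Giorgi's iteration therefore gives, for every $k\in\R$ and every small square centered on the axis,
\begin{equation}\label{eq:locmax}
\sup_{D_{\rho/2}^+}(U-k)_+\le C\Big(\rho^{-2-\alpha}\int_{D_\rho^+}s^\alpha(U-k)_+^2\Big)^{1/2}+C\rho\|\bg\|_\infty .
\end{equation}

Let $M$ and $\omega$ be the supremum and the oscillation of $U$ in $D_{2\rho}^+$. Replacing $U$ by $-U$ if necessary, we may assume that $M-U\ge\omega/2$ at the point $(0,\rho)$. Given $\delta\in(0,1)$, the interior Harnack inequality \cite[Theorems~8.17 and 8.18]{GilTru01} yields $\gamma=\gamma(\delta)\in(0,1)$ such that
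\[
M-U\ge\gamma\omega-C_\delta\rho\|\bg\|_\infty\quad\text{in }D_\rho^+\cap\{s\ge\delta\rho\}.
\]
So either $\gamma\omega\le2C_\delta\rho\|\bg\|_\infty$, or $U\le k:=M-\gamma\omega/2$ in this region. In the second case, \eqref{eq:locmax} gives
\[
\sup_{D_{\rho/2}^+}U\le k+C\delta^{(1+\alpha)/2}\gamma\omega+C\rho\|\bg\|_\infty .
\]
We fix $\delta$ so that $C\delta^{(1+\alpha)/2}\le1/4$. In both cases,
\[
\osc_{D_{\rho/2}^+}U\le(1-\gamma/4)\osc_{D_{2\rho}^+}U+C\rho\|\bg\|_\infty .
\]
Iteration gives a H\"older modulus at the points of the axis. Combined with the interior H\"older estimate, this proves the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AndXio19} B. Andrews and C. Xiong, \emph{Gradient estimates via two-point functions for elliptic equations on manifolds}, Adv. Math. \textbf{349} (2019).

\bibitem{BFO14} N. J. Balmforth, I. A. Frigaard, and G. Ovarlez, \emph{Yielding to stress: recent developments in viscoplastic fluid mechanics}, Annu. Rev. Fluid Mech. \textbf{46} (2014).

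\bibitem{Bre71} H. Brezis, \emph{Monotonicity methods in Hilbert spaces and some applications to nonlinear partial differential equations}, in Contributions to Nonlinear Functional Analysis, Academic Press, 1971.

\bibitem{CabRos13} X. Cabr\'e and X. Ros-Oton, \emph{Sobolev and isoperimetric inequalities with monomial weights}, J. Differential Equations \textbf{255} (2013).

\bibitem{Caf77} L. A. Caffarelli, \emph{The regularity of free boundaries in higher dimensions}, Acta Math. \textbf{139} (1977).

\bibitem{DasHam99} P. Daskalopoulos and R. Hamilton, \emph{The free boundary in the Gauss curvature flow with flat sides}, J. Reine Angew. Math. \textbf{510} (1999).

\bibitem{DasLee04} P. Daskalopoulos and K.-A. Lee, \emph{Worn stones with flat sides all time regularity of the interface}, Invent. Math. \textbf{156} (2004).

\bibitem{DeSSav15} D. De Silva and O. Savin, \emph{A note on higher regularity boundary Harnack inequality}, Discrete Contin. Dyn. Syst. \textbf{35} (2015).

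\bibitem{DonJeo25} H. Dong and S. Jeon, \emph{Schauder type estimates for degenerate or singular parabolic systems with partially DMO coefficients}, arXiv, February 2025.

\bibitem{DJV24} H. Dong, S. Jeon, and S. Vita, \emph{Schauder type estimates for degenerate or singular elliptic equations with DMO coefficients}, Calc. Var. Partial Differential Equations \textbf{63} (2024).

\bibitem{DuvLio76} G. Duvaut and J.-L. Lions, \emph{Inequalities in Mechanics and Physics}, Springer, 1976.

\bibitem{FriPhi84} A. Friedman and D. Phillips, \emph{The free boundary of a semilinear elliptic equation}, Trans. Amer. Math. Soc. \textbf{282} (1984).

\bibitem{FucSer00} M. Fuchs and G. Seregin, \emph{Variational Methods for Problems from Plasticity Theory and for Generalized Newtonian Fluids}, Lecture Notes in Math. 1749, Springer, 2000.

\bibitem{GigTsu22} Y. Giga and S. Tsubouchi, \emph{Continuity of derivatives of a convex solution to a perturbed one-Laplace equation by $p$-Laplacian}, Arch. Ration. Mech. Anal. \textbf{244} (2022).

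\bibitem{GilTru01} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

\bibitem{Giu03} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{KinNir77} D. Kinderlehrer and L. Nirenberg, \emph{Regularity in free boundary problems}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{4} (1977).

\bibitem{MM65} P. P. Mosolov and V. P. Miasnikov, \emph{Variational methods in the theory of the fluidity of a viscous-plastic medium}, J. Appl. Math. Mech. \textbf{29} (1965).

\bibitem{MM66} P. P. Mosolov and V. P. Miasnikov, \emph{On stagnant flow regions of a viscous-plastic medium in pipes}, J. Appl. Math. Mech. \textbf{30} (1966).

\bibitem{PayPhi79} L. E. Payne and G. A. Philippin, \emph{Some maximum principles for nonlinear elliptic equations in divergence form with applications to capillary surfaces and to surfaces of constant mean curvature}, Nonlinear Anal. \textbf{3} (1979).

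\bibitem{SarRoq01} P. Saramito and N. Roquet, \emph{An adaptive finite element method for viscoplastic fluid flows in pipes}, Comput. Methods Appl. Mech. Engrg. \textbf{190} (2001).

\bibitem{STV21} Y. Sire, S. Terracini, and S. Vita, \emph{Liouville type theorems and regularity of solutions to degenerate or singular problems part I: even solutions}, Comm. Partial Differential Equations \textbf{46} (2021).

\bibitem{Spo93} H. Spohn, \emph{Surface dynamics below the roughening transition}, J. Phys. I France \textbf{3} (1993).

\bibitem{TTV24} S. Terracini, G. Tortone, and S. Vita, \emph{Higher order boundary Harnack principle via degenerate equations}, Arch. Ration. Mech. Anal. \textbf{248} (2024).

\bibitem{Tsu24} S. Tsubouchi, \emph{A weak solution to a perturbed one-Laplace system by $p$-Laplacian is continuously differentiable}, Math. Ann. \textbf{388} (2024).

\bibitem{Whi43} H. Whitney, \emph{Differentiable even functions}, Duke Math. J. \textbf{10} (1943).

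\end{thebibliography}

\end{document}
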